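\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The Laplacian on Artin groups and graph products]{The Laplacian on $p$-cochains on right-angled Artin groups and graph products}
\author{Claude}
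\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 58J50, 20F36; Secondary 20F65, 55N31}
\keywords{Novikov-Shubin invariants, $L^2$ cohomology, Artin groups, graph products, quasi-isometry}

\begin{abstract}
The Novikov-Shubin invariants of a group record how fast the heat trace on square-summable $p$-cochains approaches the $p$th $L^2$ Betti number.

In this paper they are calculated in every degree for every right-angled Artin group. Unless there is a spectral gap, the spectral density function of the $p$th coboundary operator is comparable to $\ep^{\beta}\abs{\log\ep}^{m}$. Here $1/\beta$ is the greatest length of a bar in the persistent homology of an explicit family of filtrations of the defining flag complex. The number $\beta$ is rational and at least $1$, and every such number occurs. Both $\beta$ and $m$ are quasi-isometry invariants among right-angled Artin groups.

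The later sections treat graph products of infinite groups, including Heisenberg groups, and give the optimal lower bound $\beta\ge1$ for the Salvetti complex of an arbitrary Artin group.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group with a finite classifying space, and let $\triangle_p$ be the Laplacian on square-summable $p$-cochains of the universal cover. The von Neumann trace $\theta_p(t)$ of $e^{-t\triangle_p}$ decreases to the $L^2$ Betti number $b_p$. The Novikov-Shubin invariant $\alpha_p(\Gamma)$ is the exponent in the rate $t^{-\alpha_p}$ at which it does so. The same exponent governs the heat flow on $p$-forms on the universal cover of a closed manifold with fundamental group $\Gamma$, provided that this cover is $p$-connected.

Beyond degree zero these numbers are hard to calculate. Schubert \cite{schubert}, sharpening inequalities of Lott \cite{lott}, showed that the Heisenberg group $H^{2n+1}$ has $\alpha_p=(n+1)/2$ for $p=n,n+1$, and $\alpha_p=n+1$ otherwise. There are also calculations for certain other nilpotent groups \cite{rumin}, for locally symmetric spaces \cite{olbrich} and for $3$-manifolds \cite{ll}, all of which rest on analysis on a Lie group.

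Two general questions lie behind this work. Lott and L\"uck \cite{ll} conjectured that the invariants are positive and rational whenever they are finite. This fails for arbitrary finite complexes \cite{grabowski, kv}, so one wants to know for which natural spaces it holds. The second question, going back to Gromov \cite{gromov}, is whether the invariants of a group depend only on its quasi-isometry class. Sauer \cite{sauer} proved this for amenable groups with finite classifying spaces.

In this paper we calculate the invariants of all right-angled Artin groups, and answer both questions for this class. Let $L$ be a finite flag complex with vertex set $V$. The group $A_L$ has one generator for each vertex, and two generators commute when the vertices are adjacent. Davis and Leary \cite{dl} found that $b_p(A_L)=\dim\widetilde H_{p-1}(L;\R)$. The Novikov-Shubin invariants turn out to depend on the persistent homology of $L$.

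Let $C_p(L)$ be the real vector space spanned by the simplices with $p$ vertices; we count the empty set as a simplex. Given $a\in[0,\infty)^V$, the \emph{level} of a simplex $\tau$ is $a(\tau)=\sum_{v\in\tau}a_v$. The level $a(c)$ of a non-zero chain $c$ is the greatest level of a simplex occurring in it. For $p\ge1$ put
\begin{equation}\label{E:lambda}
\lambda_p(a)=\max_{0\ne z\in\partial C_p(L)}\Bigl(\,\min_{\partial w=z}a(w)-a(z)\Bigr),
\end{equation}
with $\lambda_p=0$ if $C_p(L)=0$. This is the length of the longest finite bar \cite{zc} in the reduced $(p-2)$-dimensional homology of $L$, filtered by level. Barycentric coordinates identify the polyhedron $\abs L$ with a subset of $[0,\infty)^V$. On it $\lambda_p$ is a piecewise linear function with values in $[0,1]$.

Write $F_p$ for the spectral density function of the coboundary operator from $(p-1)$-cochains to $p$-cochains, with the kernel left out. Our central result is the following.

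\begin{theorem}\label{T:main}
Let $L$ be a finite flag complex and $p\ge1$. If $\lambda_p$ vanishes on $\abs L$, then the function $F_p$ of $A_L$ vanishes near $0$, and we set $\beta_p=\infty$. Otherwise
\[
F_p(\ep)\asymp\ep^{\beta_p}\abs{\log\ep}^{m_p}\qquad(\ep\to0),
\]
where $1/\beta_p$ is the maximum of $\lambda_p$ on $\abs L$, and $m_p$ is the dimension of the set on which the maximum is attained.
\end{theorem}

\begin{corollary}\label{C:NS}
With $\beta_0=\infty$, we have $\alpha_p(A_L)=\frac12\min(\beta_p,\beta_{p+1})$ for all $p\ge0$. Every finite value is a rational number $\ge\frac12$. Conversely, every rational number $\ge\frac12$ is a Novikov-Shubin invariant of some right-angled Artin group.
\end{corollary}

The logarithms do occur. If $L$ is a path with four vertices, then $\theta_2(t)\asymp t^{-1/2}\log t$. Both exponents are geometric:

\begin{theorem}\label{T:QI}
Let $\Gamma$ be a group with a finite classifying space which is quasi-isometric to $A_L$. Then there is a constant $C$ such that $F_p^{A_L}(\ep)\le CF_p^{\Gamma}(C\ep)$ for all small $\ep$. In particular, quasi-isometric right-angled Artin groups have the same $\beta_p$, $m_p$ and $\alpha_p$.
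\end{theorem}

Our method replaces the Plancherel decomposition by a finite, non-orthogonal decomposition of $\ell^2(A_L)$, with one summand for each simplex of $L$. On each summand the cochain complex becomes a family of finite weighted simplicial complexes. The decomposition is modelled on the one used by Davis, Dymara, Januszkiewicz and Okun \cite{ddjo} for weighted $L^2$ cohomology of Coxeter groups. The new point is that it can be made to split the complex by a bounded isomorphism, so that it preserves the spectrum near zero as well as the harmonic cochains. Weighted versions of $C_*(L)$ also appear in the homology of Artin kernels \cite{ps}. The principle that exponentially small eigenvalues are governed by lengths of bars is known for the Witten Laplacian \cite{lnv}.

The method applies to any graph product of infinite groups with finite classifying spaces; the $L^2$ Betti numbers of these groups were found by Davis and Okun \cite{do}. In Section~\ref{S:products} we reduce their heat traces to those of the vertex groups. Combined with \cite{schubert}, this gives all the invariants of a graph product of Heisenberg groups. In the final section we prove positivity, with the best possible bound, for all Artin groups.

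\begin{theorem}\label{T:Artin}
For the Salvetti complex of any finitely generated Artin group and any $p\ge1$, we have $F_p(\ep)\le C\ep\abs{\log\ep}^{p-1}$ for all small $\ep$. For each $p$ this rate is attained by a right-angled Artin group.
\end{theorem}

The Salvetti complex is a classifying space in spherical type \cite{deligne}, and a recent preprint \cite{openai} proves this for all Artin groups; our proof does not use asphericity. We do not determine the exact exponents for Artin groups which are not right-angled, and we do not settle the quasi-isometry question for arbitrary groups.

\section{Novikov-Shubin invariants}

Our reference for this section is \cite[Chapter 2]{luck}. Let $\N(\Gamma)$ be the von Neumann algebra of operators on $\ell^2(\Gamma)$ which commute with left translations, and let $\Tr$ be its trace. Consider a finite cochain complex of finitely generated Hilbert $\N(\Gamma)$-modules, with differentials $d_p\colon C^{p-1}\to C^p$. We put
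\[
F_p(\ep)=\Tr\mathbf 1_{(0,\ep]}(\abs{d_p}),\qquad b_p=\Tr\mathbf 1_{\{0\}}(\triangle_p),\qquad \theta_p(t)=\Tr e^{-t\triangle_p},
\]
so that
\begin{equation}\label{E:heat}
\theta_p(t)-b_p=\int_0^\infty e^{-t\ep^2}\,d(F_p+F_{p+1})(\ep).
\end{equation}
The $p$th Novikov-Shubin invariant is
\[
\alpha_p=-\lim_{t\to\infty}\frac{\log(\theta_p(t)-b_p)}{\log t}\in[0,\infty],
\]
when the limit exists. This is the normalization of \cite{schubert}. The $p$th invariant of \cite{ll, luck} is the exponent of $F_p$, which we call $\beta_p$.

We write $F\asymp F'$ if the ratio lies between two positive constants. We write $F\simeq F'$ if $C^{-1}F(\ep/C)\le F'(\ep)\le CF(C\ep)$ for some $C$ and all small $\ep$. Complexes which are homotopy equivalent, and in particular complexes related by a bounded isomorphism, have $F_p\simeq F_p'$ \cite{gs}. The de Rham and cellular complexes of a covering of a closed manifold have equivalent spectral density functions \cite{efremov}. Induction from a subgroup does not change $F_p$.

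If $F_p\asymp\ep^\beta\abs{\log\ep}^m$, then its contribution to \eqref{E:heat} is $\asymp t^{-\beta/2}(\log t)^m$. If $F_p$ vanishes near $0$, its contribution decays exponentially.

\section{An explicit formula for the coboundary operator}

It costs nothing to work with graph products from the start. Given groups $G_v$ for $v\in V$, let $G$ be the quotient of their free product in which $G_v$ commutes with $G_w$ whenever $v$ and $w$ are adjacent. For a simplex or a full subcomplex $\Lambda$, let $G_\Lambda$ be the subgroup generated by the groups at its vertices. We use three consequences of the normal form theorem \cite{green}. The group $G_\Lambda$ is the graph product over $\Lambda$. For a simplex $\sigma$, the subgroups $G_\sigma=\prod_{v\in\sigma}G_v$ and $G_{\Lk\sigma}$ generate their direct product. If $v$ and $w$ are distinct and not adjacent, then $G_v$ and $G_w$ generate their free product.

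Put $H=\ell^2(G)$, and regard each $\N(G_v)$ as a subalgebra of $\N(G)$. If operators $T_v\in\N(G_v)$ are given and $\tau$ is a simplex, we write $T_\tau$ for the product of the commuting operators $T_v$, $v\in\tau$.

Let $C^*(L)$ be the exterior algebra over $\mathbb C$ on generators $e_v$, modulo the monomials which are not supported on a simplex. It has an orthonormal basis $e_\tau$ indexed by the simplices, where $e_\tau$ has degree $\abs\tau$.

\begin{definition}
For $T_v\in\N(G_v)$, let $K(L,T)$ be the complex $H\otimes C^*(L)$ with differential
\[
d(he_\tau)=\sum_{v\in V}(T_vh)\,e_v\wedge e_\tau .
\]
\end{definition}

A term of this sum is non-zero only if $v\notin\tau$ and $\tau\cup\{v\}$ is a simplex. In that case $\N(G_v)$ commutes with $\N(G_\tau)$. This gives $d^2=0$, and also the following lemma.

\begin{lemma}\label{L:gauge}
If $T_v=B_vy_v$ with $y_v,B_v\in\N(G_v)$ and $B_v$ invertible, then $B\colon he_\tau\mapsto(B_\tau h)e_\tau$ is an isomorphism from $K(L,y)$ to $K(L,T)$.
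\end{lemma}

The Salvetti complex of $A_L$ is a union of tori, one for each simplex, and is a classifying space \cite{cd}. The $\ell^2$ cochain complex of its universal cover is $K(L,T)$ with $T_v=t_v-1$, where $t_v$ is right translation by the generator of $G_v=\Z$. The operator $T_v$ is normal and injective. By Lemma~\ref{L:gauge} we may therefore replace it by $x_v=\abs{t_v-1}$.

\section{Commuting projections and subspaces}\label{S:decomp}

In this section $x_v$ is any positive injective element of $\N(G_v)$. Let $M$ be the number of simplices of $L$, and put $\eta=1/(4M^2)$. Since $x_v$ is injective, we can choose $\delta\in(0,1]$ so that each of the projections
\[
P_v=\mathbf 1_{[0,\delta]}(x_v)
\]
has trace at most $\eta^2/4$. Put $y_v=P_vx_v+1-P_v$. Then $0\le y_v\le1$ and $1-y_v=(1-y_v)P_v$. By Lemma~\ref{L:gauge}, the complexes $K(L,x)$ and $K(L,y)$ are isomorphic.

For a simplex $\sigma$, let $Q_\sigma$ be the projection onto the intersection of the kernels of the $P_w$, for $w$ a vertex of $\Lk\sigma$. Here $\Lk\emptyset=L$. The projection $Q_\sigma$ lies in $\N(G_{\Lk\sigma})$, so it commutes with $\N(G_\sigma)$, and
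\[
\Tr Q_\sigma\ge1-\sum_w\Tr P_w\ge\tfrac12 .
\]
We define
\[
H_\sigma=P_\sigma Q_\sigma H .
\]
This subspace is invariant under $x_v$ for $v\in\sigma$, and on it $y_v=x_v$ for these $v$.

\begin{lemma}\label{L:angle}
If $h\in H_\sigma$ and $w\notin\sigma$, then $\norm{P_wh}\le\eta\norm h$.
\end{lemma}

\begin{proof}
If $w\in\Lk\sigma$, then $P_wh=0$. Otherwise, since $L$ is flag, some $v\in\sigma$ is not adjacent to $w$. As $h=P_vh$, it is enough to show that $\norm{P_vP_w}\le\eta$, and we may compute this norm on $\ell^2(G_v*G_w)$.

Let $\pi_v$ be the projection onto the span of the reduced words ending in a letter of $G_v$, and define $\pi_w$ likewise. Each coset $gG_v$ contains exactly one word which does not end in $G_v$. Hence $(1-\pi_v)P_v(1-\pi_v)=\Tr(P_v)(1-\pi_v)$, and $\norm{P_v(1-\pi_v)}\le\eta/2$. The same holds for $w$. Since $\pi_v=\pi_v(1-\pi_w)$,
\[
\norm{P_vP_w}\le\norm{P_v(1-\pi_v)}+\norm{(1-\pi_w)P_w}\le\eta. \qedhere
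\]
\end{proof}

\begin{lemma}\label{L:sum}
The sum map $\Sigma\colon\bigoplus_\sigma H_\sigma\to H$ is an isomorphism, and $\norm{\Sigma^{-1}}\le2$. For each $\sigma$ we have $P_\sigma H=\sum_{\sigma'\supseteq\sigma}H_{\sigma'}$.
\end{lemma}

\begin{proof}
Let $h_\sigma\in H_\sigma$ and $h_{\sigma'}\in H_{\sigma'}$ with $\sigma\ne\sigma'$; say $w\in\sigma'\setminus\sigma$. Then
\[
\abs{\langle h_\sigma,h_{\sigma'}\rangle}=\abs{\langle P_wh_\sigma,h_{\sigma'}\rangle}\le\eta\norm{h_\sigma}\norm{h_{\sigma'}}.
\]
Thus $\norm{\sum h_\sigma}^2\ge(1-M\eta)\sum\norm{h_\sigma}^2\ge\frac14\sum\norm{h_\sigma}^2$. In particular every sum of subspaces $H_{\sigma'}$ is closed.

We prove the last assertion by downward induction on $\sigma$. The sum is clearly contained in $P_\sigma H$. Suppose that $h\in P_\sigma H$ is orthogonal to it. By induction, $h$ is orthogonal to $P_wP_\sigma H$ for each $w\in\Lk\sigma$, so $P_wh=0$ for these $w$. Then $h\in H_\sigma$, and hence $h=0$. The case $\sigma=\emptyset$ shows that $\Sigma$ is onto.
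\end{proof}

Let $\widetilde K_\sigma$ be the complex $P_\sigma H\otimes C^*(L)$ with differential
\[
d_\sigma=\sum_{v\in\sigma}x_v\,e_v\wedge{}+\sum_{w\notin\sigma}e_w\wedge{},
\]
and let $K_\sigma=H_\sigma\otimes C^*(L)$ be its image under $Q_\sigma$. Only commuting operators appear in $d_\sigma$. Define
\[
\Psi_\sigma\colon\widetilde K_\sigma\to K(L,y),\qquad \Psi_\sigma(he_\tau)=(y_{\tau\setminus\sigma}h)\,e_\tau .
\]

\begin{theorem}\label{T:split}
Each $\Psi_\sigma$ is a cochain map. Their restrictions to the subcomplexes $K_\sigma$ define a bounded isomorphism
\[
\Psi\colon\bigoplus_\sigma K_\sigma\longrightarrow K(L,y).
\]
The $K_\sigma$-component of $\Psi^{-1}\Psi_\sigma$ is $Q_\sigma$.
\end{theorem}

\begin{proof}
Let $h\in P_\sigma H$, and suppose that $e_u\wedge e_\tau\ne0$. If $u\notin\sigma$, then $y_uy_{\tau\setminus\sigma}h=y_{(\tau\cup u)\setminus\sigma}h$. If $u\in\sigma$, then $y_u$ commutes with $y_{\tau\setminus\sigma}$, so $y_uy_{\tau\setminus\sigma}h=y_{(\tau\cup u)\setminus\sigma}x_uh$. These identities say that $d\Psi_\sigma=\Psi_\sigma d_\sigma$.

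On the coefficients of $e_\tau$, the map $\Psi$ is $(h_\sigma)\mapsto\sum_\sigma y_{\tau\setminus\sigma}h_\sigma$. The $y_w$ are contractions, so Lemma~\ref{L:angle} gives
\[
\norm{y_{\tau\setminus\sigma}h_\sigma-h_\sigma}\le\sum_{w\in\tau\setminus\sigma}\norm{(1-y_w)P_wh_\sigma}\le M\eta\norm{h_\sigma}.
\]
This block of $\Psi$ therefore differs from $\Sigma$ by at most $M^{3/2}\eta\le\frac14$ in norm. It is invertible by Lemma~\ref{L:sum}.

Finally, write $h\in P_\sigma H$ as $\sum_{\sigma'\supseteq\sigma}h_{\sigma'}$. The terms with $\sigma'\ne\sigma$ are killed by $Q_\sigma$, so $h_\sigma=Q_\sigma h$. Moreover
\[
y_{\tau\setminus\sigma}h_{\sigma'}=y_{\tau\setminus\sigma'}\bigl(y_{(\tau\cap\sigma')\setminus\sigma}h_{\sigma'}\bigr),
\]
and the vector in parentheses lies in $H_{\sigma'}$. So $\Psi_\sigma(h_{\sigma'}e_\tau)\in\Psi(K_{\sigma'})$, which proves the last assertion.
\end{proof}

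For $\xi\in(0,1]^V$, consider the differential $d(\xi)=\sum_v\xi_v\,e_v\wedge{}$ on the finite-dimensional space $C^*(L)$. It is conjugate, by $\diag(\xi_\tau)$, to the augmented simplicial coboundary. Let $N_p(\ep,\xi)$ be the number of singular values of $d_p(\xi)$ in $(0,\ep]$. Let $\mu_v$ be the spectral measure of $x_v$ with respect to the trace, and put
\begin{equation}\label{E:Fsigma}
F_{p,\sigma}(\ep)=\int_{(0,\delta]^\sigma}N_p(\ep,\xi)\prod_{v\in\sigma}d\mu_v(\xi_v),\qquad\text{where }\xi_w=1\text{ for }w\notin\sigma .
\end{equation}

\begin{corollary}\label{C:density}
The complex $K(L,x)$ has $F_p\simeq\sum_\sigma F_{p,\sigma}$ and $b_p=\dim\widetilde H_{p-1}(L;\R)$.
\end{corollary}

\begin{proof}
The trace on $\N(G_\sigma\times G_{\Lk\sigma})$ is the product of the traces on the factors. So the spectral density function of $K_\sigma$ is $\Tr(Q_\sigma)F_{p,\sigma}$, and $\frac12\le\Tr Q_\sigma\le1$. Similarly $K_\sigma$ has Betti numbers $\dim H_\sigma\cdot\dim\widetilde H_{p-1}(L;\R)$, and $\sum_\sigma\dim H_\sigma=1$.
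\end{proof}

The second statement recovers the theorem of Davis and Leary for $A_L$.

\section{The spectrum of a weighted simplicial complex}

We now estimate the integrand in \eqref{E:Fsigma}. In this section constants depend only on $L$.

The level of a chain depends only on its support. Hence $\lambda_p$ is obtained from the finitely many integral linear forms $a\mapsto a(\tau)$ by taking maxima, minima and differences. It is therefore Lipschitz and positively homogeneous. Also $\abs L$ has a subdivision into simplices with rational vertices, on each of which $\lambda_p$ is affine. Since $a(\partial w)\le a(w)$, we have $\lambda_p\ge0$. For $a\in\abs L$ all levels lie in $[0,1]$, so $\lambda_p(a)\le1$.

\begin{proposition}\label{P:bar}
Suppose that $C_p(L)\ne0$. For $a\in[0,\infty)^V$, let $s_p(a)$ be the least non-zero singular value of $d_p(\xi)$, where $\xi_v=e^{-a_v}$. Then
\[
C^{-1}e^{-\lambda_p(a)}\le s_p(a)\le Ce^{-\lambda_p(a)}.
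\]
\end{proposition}

\begin{proof}
The transpose of $d_p(\xi)$ is the real matrix $X^{-1}\partial X$, where $X=\diag(\xi_\tau)$. So, with $\norm c_a^2=\sum_\tau e^{2a(\tau)}c_\tau^2$ and $B=\partial C_p(L)$,
\[
\frac1{s_p(a)}=\max_{0\ne z\in B}\ \min_{\partial w=z}\frac{\norm w_a}{\norm z_a}.
\]
Call a subspace spanned by simplices a coordinate subspace. There are only finitely many of them, which makes all the constants below independent of $a$. Distances and unmarked norms are Euclidean.

We first bound $1/s_p(a)$ from above. Let $c_1<\dots<c_r$ be the levels of the simplices in $C_{p-1}(L)$. Let $U_i$ be the span of those of level at most $c_i$, and put $U_0=0$. Write $z\in B$ as $\sum z_i$, where $z_i$ lies in the orthogonal complement of $B\cap U_{i-1}$ in $B\cap U_i$. Then
\[
\norm{z_i}\le\dist(z,B\cap U_{i-1})\le C\dist(z,U_{i-1})\le Ce^{-c_i}\norm z_a .
\]
By \eqref{E:lambda}, $z_i$ is the boundary of a chain in the coordinate subspace of level at most $c_i+\lambda_p(a)$. We can choose such a chain $w_i$ with $\norm{w_i}\le C\norm{z_i}$. Then $\norm{w_i}_a\le Ce^{\lambda_p(a)}\norm z_a$, and $w=\sum w_i$ gives the bound.

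For the other direction, choose $z_0$ attaining the maximum in \eqref{E:lambda}, and put $c=a(z_0)$. Let $U\subset C_{p-1}(L)$ be spanned by the simplices of level at most $c$. Let $W\subset C_p(L)$ be spanned by those of level less than $c+\lambda_p(a)$. Then $B\cap U\not\subset\partial W$. For each pair of coordinate subspaces with this property, fix once and for all a unit vector $z\in(B\cap U)\setminus\partial W$. If $\partial w=z$, then $\dist(w,W)\ge C^{-1}$, and so $\norm w_a\ge C^{-1}e^{c+\lambda_p(a)}$. As $\norm z_a\le e^c$, this completes the proof.
\end{proof}

\section{Calculation of Novikov-Shubin invariants}\label{S:calc}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume that $C_p(L)\ne0$. Apply Corollary~\ref{C:density} with $x_v=\abs{t_v-1}$. The measure $\mu_v$ has density $\frac2\pi(4-\xi^2)^{-1/2}$, which lies between positive constants on $(0,1]$.

The function $F_{p,\emptyset}$ vanishes near $0$. For $\sigma\ne\emptyset$, substitute $\xi_v=\delta e^{-a_v}$ in \eqref{E:Fsigma}. The integrand is bounded, and it is non-zero exactly when the least non-zero singular value is at most $\ep$. Put
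\[
I_\sigma(T)=\int_{\{a\in[0,\infty)^\sigma:\ \lambda_p(a)\ge T\}}e^{-\sum_va_v}\,da .
\]
Proposition~\ref{P:bar} and the Lipschitz property of $\lambda_p$ give
\[
C^{-1}I_\sigma(\abs{\log\ep}+C)\le F_{p,\sigma}(\ep)\le CI_\sigma(\abs{\log\ep}-C).
\]
If $\lambda_p$ vanishes on $\abs L$, then $I_\sigma(T)=0$ for $T>0$, and $F_p$ vanishes near $0$.

Otherwise, subdivide $\abs L$ so that $\lambda_p$ is affine on each simplex. Let $u_1,\dots,u_k$ be the vertices of a simplex of top dimension in the subdivision of $\sigma$, and put $c_i=\lambda_p(u_i)$. On the cone over this simplex write $a=\sum s_iu_i$. Then $\sum a_v=\sum s_i$ and $\lambda_p(a)=\sum c_is_i$. So the cone contributes to $I_\sigma(T)$ a constant multiple of the probability that $\sum c_is_i\ge T$, where the $s_i$ are independent standard exponential variables.

Suppose that $c=\max c_i$ is positive and is attained $r$ times. Then this probability is $\asymp T^{r-1}e^{-T/c}$. Indeed, this is the tail of the sum of the $r$ terms with $c_i=c$, and the sum $R$ of the other terms is non-negative and has $\mathbb E\,e^{R/c}<\infty$.

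The maximum of $\lambda_p$ is attained exactly on the subcomplex spanned by the maximizing vertices of the subdivision. Adding up over all cones gives $\sum_\sigma I_\sigma(T)\asymp T^{m_p}e^{-\beta_pT}$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:NS}]
The formula for $\alpha_p$ follows from \eqref{E:heat}. The maximum of $\lambda_p$ is attained at a rational point and is at most $1$, so a finite $\beta_p$ is rational and at least $1$. For $1\le q\le n$, Appendix~\ref{A:examples} gives a flag complex of dimension $n-1$ with $\beta_n=n/q$. It has $\beta_{n+1}=\infty$, and so $\alpha_n=n/(2q)$.
\end{proof}

The theorem also says when zero lies in the spectrum. For $p\ge1$, the operator $\triangle_p$ is invertible if and only if $\widetilde H_{p-1}(L;\R)=0$ and both $\lambda_p$ and $\lambda_{p+1}$ vanish on $\abs L$.

\begin{remark}
Let $L$ be a tree with at least one edge, and take $p=2$. If $L$ is a single edge, then $\lambda_2(a)=\min_va_v$ and $(\beta_2,m_2)=(2,0)$, as expected for $\Z^2$. If $L$ has diameter $2$, then $\lambda_2$ equals $1$ only at the central vertex, so $(\beta_2,m_2)=(1,0)$. If the diameter is at least $3$, then $\lambda_2=1$ along every edge which does not end in a leaf, so $(\beta_2,m_2)=(1,1)$. These three cases are exactly the quasi-isometry classes found by Behrstock and Neumann \cite{bn}.
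\end{remark}

\section{Quasi-isometries}

The usual proof that $F_p$ is a homotopy invariant compares von Neumann dimensions, and these need not be respected by a quasi-isometry of non-amenable groups. However, Theorem~\ref{T:split} shows that all of the spectrum near zero is accounted for by cochains supported near flats. On a flat, dimensions can be counted with F\o lner sets.

\begin{proof}[Proof of Theorem~\ref{T:QI}]
By Corollary~\ref{C:density}, it is enough to prove $F_{p,\sigma}(\ep)\le CF_p^\Gamma(C\ep)$ for each $\sigma\ne\emptyset$. The constants below do not depend on $\ep$.

\emph{Test cochains.} Write $T_v=t_v-1=B_vy_v$, with $B_v$ invertible in $\N(G_v)$. Let $J=B\Psi_\sigma$, a cochain map from $\widetilde K_\sigma$ to the cochain complex of $A_L$. Explicitly,
\begin{equation}\label{E:J}
J(he_\tau)=(T_{\tau\setminus\sigma}B_{\tau\cap\sigma}h)\,e_\tau .
\end{equation}
The subspace $\ell^2(G_\sigma)\otimes C^*(L)$ is invariant under $P_\sigma$, $d_\sigma$ and $d_\sigma^*$. On its part of degree $p-1$, let $E$ be the projection $P_\sigma\mathbf 1_{(0,\ep]}(\abs{d_\sigma})$. It is equivariant for $G_\sigma\cong\Z^\sigma$, and its von Neumann trace is $F_{p,\sigma}(\ep)$.

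Let $\omega$ be in the range of $E$. Then $\norm{dJ\omega}\le C\ep\norm\omega$. By Theorem~\ref{T:split}, a fixed bounded cochain map sends $J\omega$ to $Q_\sigma\omega\in K_\sigma$. This vector is orthogonal to $\ker d_\sigma$, because $\omega$ is and $Q_\sigma$ commutes with $d_\sigma$. Its squared norm is $\Tr(Q_\sigma)\norm\omega^2$, because $Q_\sigma\in\N(G_{\Lk\sigma})$. Hence
\[
\dist(J\omega,\ker d)\ge c\norm\omega
\]
for some $c>0$.

\emph{Transport to $\Gamma$.} Both universal covers are uniformly contractible. So the quasi-isometry gives a cochain map $f$ from the complex of $A_L$ to that of $\Gamma$, a cochain map $g$ in the other direction, and a homotopy $k$ with $gf=1+dk+kd$. These maps have finite propagation and are bounded on $\ell^2$; see \cite[Section 8]{gromov} or \cite{bp}. For small $\ep$,
\[
\norm g\,\dist(fJ\omega,\ker d)\ge\dist(J\omega,\ker d)-\norm k\norm{dJ\omega}\ge\tfrac c2\norm\omega,
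\]
while $\norm{dfJ\omega}\le C\ep\norm\omega$. Let $\Pi=\mathbf 1_{(0,K\ep]}(\abs{d_p})$, formed in the complex of $\Gamma$. The component of $fJ\omega$ in the spectral subspace for $(K\ep,\infty)$ has norm at most $(C/K)\norm\omega$. For a large constant $K$ we conclude that
\begin{equation}\label{E:lower}
\norm{\Pi fJ\omega}\ge c'\norm\omega
\end{equation}
with $c'>0$.

\emph{Counting.} By \eqref{E:J} we have $JE=T'E'$. Here $E'=\diag(B_{\tau\cap\sigma})E$ is an equivariant operator on $\ell^2(G_\sigma)\otimes C^{p-1}(L)$ of norm at most $C$, and $T'=\diag(T_{\tau\setminus\sigma})$ has finite propagation. Let $\chi$ be multiplication by the indicator function of a cube $\Omega\subset\Z^\sigma$. With $\norm\cdot_2$ the Hilbert--Schmidt norm,
\[
\norm{E\chi}_2^2=\abs\Omega\,F_{p,\sigma}(\ep),\qquad \norm{(1-\chi)E'\chi}_2^2=o(\abs\Omega)
\]
as $\Omega$ grows. The second estimate holds because $E'$ is convolution by a square-summable kernel.

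The range of $fT'\chi$ is supported on a set of at most $C\abs\Omega$ cells; let $\chi'$ be the projection onto their span. Each diagonal entry of $\Pi$ is at most $\Tr\Pi$, so $\norm{\Pi\chi'}_2^2\le C\abs\Omega\,F_p^\Gamma(K\ep)$. By \eqref{E:lower},
\begin{align*}
c'^2\abs\Omega\,F_{p,\sigma}(\ep)&\le\norm{\Pi fT'E'\chi}_2^2\le2\norm{\Pi\chi'fT'\chi E'\chi}_2^2+o(\abs\Omega)\\
&\le C\abs\Omega\,F_p^\Gamma(K\ep)+o(\abs\Omega).
\end{align*}
Dividing by $\abs\Omega$ and letting $\Omega$ grow proves the inequality. If $\Gamma$ is also a right-angled Artin group, we apply it in both directions and use Theorem~\ref{T:main}.
\end{proof}

\section{General graph products}\label{S:products}

Now let each $G_v$ be an infinite group with a finite classifying space $Y_v$, which we take to have one vertex. The subcomplex $Y=\bigcup_{\tau\in L}\prod_{v\in\tau}Y_v$ of $\prod_vY_v$ is a classifying space for $G$ \cite{davis}.

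Let $C_v$ be the $\ell^2$ cochain complex of the universal cover of $Y_v$. Its first differential is injective, since $G_v$ is infinite. Write its polar decomposition as $U_vx_v$. Then $x_v\in\N(G_v)$ is positive and injective, and $U_v$ is an isometry. The complex $C_v$ is the orthogonal sum of the subcomplex $\ell^2(G_v)\to U_v\ell^2(G_v)$ and a subcomplex $R_v$ which lies in positive degrees.

\begin{theorem}\label{T:product}
The $\ell^2$ cochain complex of the universal cover of $Y$ is unitarily isomorphic to
\[
\bigoplus_{\rho\in L}\Ind_{G_\rho\times G_{\Lk\rho}}^{G}\Bigl(\bigotimes_{v\in\rho}R_v\otimes K(\Lk\rho,x)\Bigr),
\]
where $K(\Lk\rho,x)$ is formed over $G_{\Lk\rho}$. Consequently
\begin{equation}\label{E:product}
\theta_p(G)=\sum_{\rho\in L}\ \sum_{j+\sum_{v\in\rho}i_v=p}\theta_j\bigl(K(\Lk\rho,x)\bigr)\prod_{v\in\rho}\theta_{i_v}(R_v).
\end{equation}
\end{theorem}

\begin{proof}
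A cell of $Y$ is a product of cells of positive dimension in the $Y_v$, with $v$ running over a simplex $\tau$. So the cochains form the module
\[
\bigoplus_{\tau}\Ind_{G_\tau}^G\bigotimes_{v\in\tau}C_v^{>0},\qquad C_v^{>0}=U_v\ell^2(G_v)\oplus R_v .
\]
The differential is a signed sum over $v\in V$. If $v\in\tau$, the $v$th term is the differential of $C_v^{>0}$, which kills $U_v\ell^2(G_v)$ and preserves $R_v$. If $v\in\Lk\tau$, it adjoins a factor by means of $U_vx_v$. Otherwise it is zero.

Expand the tensor products, and let $\rho\subset\tau$ be the set of vertices at which the summand $R_v$ is chosen. The differential does not change $\rho$. For fixed $\rho$, the remaining vertices of $\tau$ run over the simplices of $\Lk\rho$. Identifying $U_v\ell^2(G_v)$ with $\ell^2(G_v)e_v$ gives the stated summand. Formula \eqref{E:product} follows because heat traces multiply under tensor products.
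\end{proof}

The first factor in \eqref{E:product} is described by Corollary~\ref{C:density} and Proposition~\ref{P:bar}. We carry this out when $G_v$ is a lattice in the Heisenberg group $H^{2n_v+1}$. For $1\le i\le2n_v+1$ put
\[
\gamma_{v,i}=\begin{cases}\frac12(n_v+1),&i=n_v,\ n_v+1,\\ n_v+1,&\text{otherwise.}\end{cases}
\]
For a full subcomplex $\Lambda$, let $\lambda_j^\Lambda$ be the function \eqref{E:lambda} of $\Lambda$, with $\lambda_0^\Lambda=0$. Put
\[
\kappa_j(\Lambda)=\min_{a\in\abs\Lambda}\frac{\sum_v(n_v+1)a_v}{\max\bigl(\lambda_j^\Lambda(a),\lambda_{j+1}^\Lambda(a)\bigr)}\in(0,\infty].
\]
Let $\kappa_j'(\Lambda)=0$ if $\widetilde H_{j-1}(\Lambda;\R)\ne0$, and $\kappa_j'(\Lambda)=\kappa_j(\Lambda)$ otherwise. If $\Lambda$ has no vertices, then $\kappa_j(\Lambda)=\infty$ and $\widetilde H_{-1}(\Lambda;\R)=\R$.

\begin{corollary}
For a graph product $G$ of lattices in Heisenberg groups, $\alpha_p(G)$ is the least of $\kappa_p(L)$ and the numbers
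\[
\kappa_j'(\Lk\rho)+\sum_{v\in\rho}\gamma_{v,i_v},\qquad\text{where }\rho\ne\emptyset\text{ and }j+\sum_{v\in\rho}i_v=p .
\]
In particular it is positive, and rational when finite.
\end{corollary}

\begin{proof}
We have $\theta_i(R_v)=t^{-\gamma_{v,i}+o(1)}$. For $i\ge2$ this is \cite[Corollary 8.1]{schubert}; see also \cite{rumin}. For $i=1$ we must remove the exact forms, whose heat trace is that of the functions and has exponent $n_v+1$. This makes no difference if $n_v=1$. If $n_v\ge2$, the lowest eigenvalue on $1$-forms in the representation with parameter $k>0$ is $k^2+(n_v-1)k$, which is below the lowest eigenvalue $k^2+n_vk$ on functions \cite[Theorem 7.1]{schubert}. Its eigenforms are therefore coclosed, and they already give the exponent $n_v+1$.

The spectrum on functions gives $\mu_v((0,s])\asymp s^{2n_v+2}$. So $\mu_v((e^{-K}s,s])\asymp s^{2n_v+2}$ for a large constant $K$. Cut the domain of $a$ into cubes of side $K$, on each of which $\lambda_j^\Lambda$ varies by a bounded amount. The argument of Section~\ref{S:calc} then applies with density $\exp(-\sum(2n_v+2)a_v)$, and shows that $K(\Lambda,x)$ has $\alpha_j=\kappa_j(\Lambda)$.

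Now use \eqref{E:product}. Only the summand $\rho=\emptyset$ has harmonic cochains, and it contributes the exponent $\kappa_p(L)$. In the other summands the first factor tends to a positive constant exactly when $\widetilde H_{j-1}(\Lk\rho;\R)\ne0$.
\end{proof}

\section{General Artin groups}

Let $W$ be a Coxeter group of finite rank and $A$ its Artin group. The nerve $L$ is the simplicial complex of the sets $T$ of generators for which $W_T$ is finite; it need not be flag. Write $\ell(w)$ for the length of $w\in W$, and $\tilde w\in A$ for its positive lift. For $S\subset T\in L$, let $W_T^S$ be the set of shortest representatives of the cosets $wW_S$ in $W_T$. Put
\[
y_{T,S}=\sum_{w\in W_T^S}(-1)^{\ell(w)}\tilde w,\qquad y_T=y_{T,\emptyset}.
\]
Then $y_T=y_{T,S}\,y_S$ and $y_\emptyset=1$. The Salvetti complex has one cell $e_T$ of dimension $\abs T$ for each $T\in L$, and in its universal cover
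\begin{equation}\label{E:salvetti}
\partial e_T=\sum_{S\subset T,\ \abs S=\abs T-1}[T:S]\;y_{T,S}\,e_S,
\end{equation}
where $[T:S]$ is the simplicial incidence number \cite{ds, squier}.

For $T\ne\emptyset$, let $\Delta_T$ be the lift of the longest element of $W_T$. We use two standard facts \cite{deligne, vdl}. The Artin group $A_T$ of $W_T$ embeds in $A$, and $\Delta_T^2$ is central in it. Also, if $\emptyset\ne S_1\subsetneq\dots\subsetneq S_k\subset T$, then the commuting elements $\Delta_{S_i}^2$ are a basis of a free abelian group. Indeed, the first homology of the pure Artin group of $W_T$ is free abelian on the reflections, and $\Delta_S^2$ maps to the sum of the reflections of $W_S$.

We work in the algebra $\mathcal U(A)$ of operators affiliated to $\N(A)$, in which every injective element is invertible \cite[Chapter 8]{luck}. For a matrix $X$ over $\mathcal U(A)$, put $n(s;X)=\Tr\mathbf 1_{(s,\infty)}(\abs X)$. By \cite{fk},
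\begin{equation}\label{E:FK}
n(s+s';X+X')\le n(s;X)+n(s';X'),\qquad n(s;BXB')\le n(s;X)
\end{equation}
for contractions $B$ and $B'$. The next lemma uses the recursion which also inverts the Varchenko matrix of a hyperplane arrangement; see \cite{am}.

\begin{lemma}\label{L:inverse}
For non-empty $T\in L$, the element $y_T$ is invertible in $\mathcal U(A)$, and $n(s;y_T^{-1})\le Cs^{-1}(\log s)^{\abs T-1}$ for large $s$.
\end{lemma}

\begin{proof}
An element $w\in W_T$ lies in $W_T^S$ exactly when $S$ contains no right descent of $w$. Only the longest element has every generator as a descent. So inclusion-exclusion gives
\[
\sum_{S\subsetneq T}(-1)^{\abs S}y_{T,S}=u_T,\qquad\text{where }u_T=\pm\Delta_T-(-1)^{\abs T}.
\]
Since $\Delta_T$ has infinite order, $u_T$ is invertible in $\mathcal U(A)$. By induction on $T$, the identity reads $y_T\sum_{S\subsetneq T}(-1)^{\abs S}y_S^{-1}=u_T$. So $y_T$ has a right inverse, and is therefore invertible because $\N(A)$ is finite. Iterating,
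\[
y_T^{-1}=\sum_{\emptyset\ne S_1\subsetneq\dots\subsetneq S_k=T}\pm\,u_{S_1}^{-1}u_{S_2}^{-1}\cdots u_{S_k}^{-1}.
\]
Now $u_S^{-1}=(1-\Delta_S^2)^{-1}(\pm1\pm\Delta_S)$, and $\Delta_{S_i}^2$ commutes with $\Delta_{S_j}$ for $j\le i$. So each term is the product of $\prod_i(1-\Delta_{S_i}^2)^{-1}$ and a bounded operator.

The joint spectral measure of the $\Delta_{S_i}^2$ is Haar measure on the $k$-torus. The set on which $\prod_i\abs{1-z_i}<1/s$ has measure $O(s^{-1}(\log s)^{k-1})$, and $k\le\abs T$. The lemma now follows from \eqref{E:FK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Artin}]
Let $D$ be the real matrix $([T:S])$ with $\abs T=p$, and let $D^+$ be its Moore--Penrose inverse. Write $Y_j=\diag(y_T)_{\abs T=j}$. By \eqref{E:salvetti}, the matrix of the $p$th boundary operator is $\partial=Y_pDY_{p-1}^{-1}$. So the matrix
\[
X=Y_{p-1}D^+Y_p^{-1}
\]
satisfies $\partial X\partial=\partial$. Its entries are real multiples of $y_Sy_T^{-1}$ with $\abs T=p$. Hence $n(s;X)\le Cs^{-1}(\log s)^{p-1}$, by Lemma~\ref{L:inverse} and \eqref{E:FK}.

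The Moore--Penrose inverse of $\partial$ over $\mathcal U(A)$ satisfies $\partial^+=(\partial^+\partial)X(\partial\partial^+)$, and the two outer factors are projections. Therefore
\[
F_p(\ep)\le n\bigl(\tfrac1{2\ep};\partial^+\bigr)\le n\bigl(\tfrac1{2\ep};X\bigr)\le C\ep\abs{\log\ep}^{p-1}.
\]
The rate is attained by the complex $L_{p,p}$ of Appendix~\ref{A:examples}.
\end{proof}

\appendix

\section{Complexes with prescribed invariants}\label{A:examples}

Fix integers $1\le q\le n$. Take vertices $v_1,\dots,v_n$, and a vertex $w_S$ for each $S\subset\{1,\dots,n\}$ with $1\le\abs S\le q-1$. Join all the $v_i$ to each other. Join $v_i$ to $w_S$ when $i\notin S$, and join $w_S$ to $w_{S'}$ when $S\subsetneq S'$. Let $L_{n,q}$ be the flag complex of this graph. For example, $L_{n,1}$ is a simplex and $L_{2,2}$ is a path with four vertices.

\begin{proposition}
The complex $L_{n,q}$ has dimension $n-1$ and $\beta_n=n/q$. If $q=n$, then $m_n=n-1$.
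\end{proposition}

\begin{proof}
A simplex consists of a chain of vertices $w_S$, together with some $v_i$ whose indices lie outside every set of the chain. So it has at most $n$ vertices. Those with exactly $n$ vertices correspond to sequences $I=(i_1,\dots,i_k)$ of distinct indices with $0\le k\le q-1$. The simplex $\sigma_I$ has vertices $v_i$ for $i\notin I$, and $w_{S_j}$ for $1\le j\le k$, where $S_j=\{i_1,\dots,i_j\}$.

Consider the face of $\sigma_I$ which omits $v_i$. If $k<q-1$, it lies in exactly one other simplex with $n$ vertices, namely $\sigma_{(I,i)}$. If $k=q-1$ it lies in no other, and we call it an outer face.

\emph{Upper bound.} Let $a\in\abs{L_{n,q}}$ and $0\ne c\in C_n(L_{n,q})$. Choose $\sigma_I$ occurring in $c$ with $a(\sigma_I)=a(c)$. Let $i_{k+1},\dots,i_q$ be the $q-k$ indices outside $I$ at which $a_{v_i}$ is smallest. For $k<j\le q$, let $f_j$ be the face of $\sigma_{(i_1,\dots,i_{j-1})}$ which omits $v_{i_j}$.

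If none of the $f_j$ occurred in $\partial c$, then each of these simplices in turn would occur in $c$. The outer face $f_q$ would then occur in $\partial c$, a contradiction. So some $f_j$ occurs in $\partial c$. It contains every vertex of $\sigma_I$ except possibly $v_{i_{k+1}},\dots,v_{i_q}$. Hence $\partial$ is injective on $C_n(L_{n,q})$, and
\[
a(c)-a(\partial c)\le\frac{q-k}{n-k}\le\frac qn .
\]
Thus $\lambda_n\le q/n$.

\emph{Lower bound.} Orient $\sigma_I$ by putting $v_i$ in position $i$ for $i\notin I$, and $w_{S_j}$ in position $i_j$. Let $c=\sum_I(-1)^k\sigma_I$. The face shared by $\sigma_I$ and $\sigma_{(I,i)}$ cancels in $\partial c$, because of the sign $(-1)^k$. The face of $\sigma_I$ which omits $w_{S_j}$, for $j<k$, is shared with the simplex obtained by interchanging $i_j$ and $i_{j+1}$. It cancels because the two orderings differ by a transposition.

So $\partial c$ consists of outer faces, and each of these contains exactly $n-q$ of the vertices $v_i$. At the barycentre $a$ of the simplex $\{v_1,\dots,v_n\}$ we have $a(c)=1$ and $a(\partial c)=1-q/n$. As $c$ is the only filling of $\partial c$, we get $\lambda_n(a)=q/n$.

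If $q=n$, the outer faces contain no $v_i$. Then $\lambda_n=1$ on the whole simplex $\{v_1,\dots,v_n\}$, and $m_n=n-1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{am}
M.~Aguiar and S.~Mahajan, \emph{Topics in hyperplane arrangements}, Math. Surveys Monogr. 226, Amer. Math. Soc., 2017.

\bibitem{bn}
J.~Behrstock and W.~Neumann, \emph{Quasi-isometric classification of graph manifold groups}, Duke Math. J. \textbf{141} (2008), 217--240.

\bibitem{bp}
M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. reine angew. Math. \textbf{558} (2003), 85--108.

\bibitem{cd}
R.~Charney and M.~W. Davis, \emph{Finite $K(\pi,1)$s for Artin groups}, Prospects in topology, Ann. of Math. Stud. 138, Princeton Univ. Press, 1995, 110--124.

\bibitem{davis}
M.~W. Davis, \emph{Right-angularity, flag complexes, asphericity}, Geom. Dedicata \textbf{159} (2012), 239--262.

\bibitem{ddjo}
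M.~W. Davis, J.~Dymara, T.~Januszkiewicz and B.~Okun, \emph{Weighted $L^2$-cohomology of Coxeter groups}, Geom. Topol. \textbf{11} (2007), 47--138.

\bibitem{dl}
M.~W. Davis and I.~J. Leary, \emph{The $\ell^2$-cohomology of Artin groups}, J. London Math. Soc. \textbf{68} (2003), 493--510.

\bibitem{do}
M.~W. Davis and B.~Okun, \emph{Cohomology computations for Artin groups, Bestvina--Brady groups, and graph products}, Groups Geom. Dyn. \textbf{6} (2012), 485--531.

\bibitem{ds}
C.~De Concini and M.~Salvetti, \emph{Cohomology of Artin groups}, Math. Res. Lett. \textbf{3} (1996), 293--297.

\bibitem{deligne}
P.~Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972), 273--302.

\bibitem{efremov}
A.~V. Efremov, \emph{Cellular decompositions and Novikov-Shubin invariants}, Russian Math. Surveys \textbf{46} (1991), 219--220.

\bibitem{fk}
T.~Fack and H.~Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

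\bibitem{grabowski}
\L.~Grabowski, \emph{Group ring elements with large spectral density}, Math. Ann. \textbf{363} (2015), 637--656.

\bibitem{green}
E.~R. Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem{gromov}
M.~Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, vol.~2, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{gs}
M.~Gromov and M.~A. Shubin, \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. \textbf{1} (1991), 375--404.

\bibitem{kv}
M.~Kotowski and B.~Vir\'ag, \emph{Dyson's spike for random Schroedinger operators and Novikov-Shubin invariants of groups}, Comm. Math. Phys. \textbf{352} (2017), 905--933.

\bibitem{vdl}
H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem{lnv}
D.~Le Peutrec, F.~Nier and C.~Viterbo, \emph{Bar codes of persistent cohomology and Arrhenius law for $p$-forms}, Ast\'erisque \textbf{450} (2024).

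\bibitem{lott}
J.~Lott, \emph{Heat kernels on covering spaces and topological invariants}, J. Differential Geom. \textbf{35} (1992), 471--510.

\bibitem{ll}
J.~Lott and W.~L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.

\bibitem{luck}
W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{olbrich}
M.~Olbrich, \emph{$L^2$-invariants of locally symmetric spaces}, Doc. Math. \textbf{7} (2002), 219--237.

\bibitem{openai}
OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{ps}
S.~Papadima and A.~I. Suciu, \emph{Toric complexes and Artin kernels}, Adv. Math. \textbf{220} (2009), 441--477.

\bibitem{rumin}
M.~Rumin, \emph{Differential geometry on C-C spaces and application to the Novikov-Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris S\'er. I \textbf{329} (1999), 985--990.

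\bibitem{sauer}
R.~Sauer, \emph{Homological invariants and quasi-isometry}, Geom. Funct. Anal. \textbf{16} (2006), 476--515.

\bibitem{schubert}
L.~Schubert, \emph{The Laplacian on $p$-forms on the Heisenberg group}, arXiv preprint, July 1998.

\bibitem{squier}
C.~C. Squier, \emph{The homological algebra of Artin groups}, Math. Scand. \textbf{75} (1994), 5--43.

\bibitem{zc}
A.~Zomorodian and G.~Carlsson, \emph{Computing persistent homology}, Discrete Comput. Geom. \textbf{33} (2005), 249--274.

\end{thebibliography}
\end{document}
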